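\documentclass{amsart}

\usepackage{amsmath,amssymb}

\newcommand{\arr}{\longrightarrow}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\A}{\mathsf{A}}
\newcommand{\Rel}{\mathcal{R}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Mov}{Mov}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Minimal subshifts and quasi-isometries of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every quasi-isometry between the derived subgroups of the topological full groups of two infinite minimal subshifts lies within bounded distance of an isomorphism. Hence these simple amenable groups are quasi-isometrically rigid, and their large-scale geometry determines the subshift up to flip conjugacy.
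\end{abstract}

\maketitle

\section{Introduction}

Minimal subshifts are a basic source of finitely generated simple amenable groups. If $X$ is an infinite minimal subshift, then the derived subgroup $\A(X)$ of its topological full group is simple and finitely generated~\cite{matui1}, and it is amenable~\cite{juschenkomonod}. V.~Nekrashevych found simple groups of intermediate growth inside such full groups~\cite{nek:burnside}, and in~\cite{nek:subst} he used growth to tell uncountably many of them apart up to quasi-isometry. For the groups $\A(X)$ themselves growth gives no information, since it is always exponential~\cite{matui2}. In this paper we find all quasi-isometries between them.

The first result (Theorem~\ref{th:main}) is that every quasi-isometry $\A(Y)\arr\A(X)$ lies within bounded distance of an isomorphism. No assumption on the entropy, complexity, or repetitivity of the subshifts is needed. It follows that $\A(X)$ and $\A(Y)$ are quasi-isometric if and only if $X$ and $Y$ are \emph{flip conjugate}, i.e., one shift is topologically conjugate to the other or to its inverse. For example, the topological entropy of $X$ is a quasi-isometry invariant of $\A(X)$.

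The second result (Theorem~\ref{th:rigid}) describes all finitely generated groups quasi-isometric to $\A(X)$. Modulo a finite normal subgroup, each of them contains $\A(X)$ as a subgroup of finite index.

The proof has two parts. A path in the Cayley graph of $\A(X)$ moves every point of $X$ along its orbit, which is a line. We show first that a quasi-isometry respects the property of moving a given point by an unbounded amount. This produces a homeomorphism $Y\arr X$. The main tool is a labeling of paths by elements of a right-angled Artin group. In the second part we show that the homeomorphism maps orbits to orbits, by following pairs of sequences that agree on a long interval.

It was known that the \emph{isomorphism} type of the topological full group, or of its derived subgroup, determines the system up to flip conjugacy~\cite{gps,bezuglyimedynets}. The idea of recovering a space from commuting subgroups comes from these papers and from~\cite{rubin}. Loops that cannot be filled at a given scale were used to study quasi-isometries of infinitely presented groups in~\cite{bowditch} and, for lamplighter groups, in~\cite{genevoistessera}. Our labeling is modeled on the map from a special cube complex to a Salvetti complex~\cite{haglundwise}. The first uncountable family of pairwise non-quasi-isometric simple groups was obtained in~\cite{mow} by a Baire category argument. The quasi-isometric classification of the measurable analogues of topological full groups is posed as a problem in~\cite{lemaitre}.

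Our theorems do not cover the groups of intermediate growth from~\cite{nek:burnside,nek:subst}. Their groupoids of germs are not Hausdorff, while Section~\ref{s:shift} relies on a free action of $\Z$. Whether these groups are also quasi-isometrically rigid is left open.

\section{Groups defined by subshifts}

\subsection{Minimal subshifts}
Throughout the paper $(X,\varphi)$ and $(Y,\psi)$ are infinite minimal subshifts over finite alphabets, with $(\varphi x)_i=x_{i+1}$. We give the definitions for $X$ and use them also for $Y$. We use the ultrametric $\dist(x,x')=2^{-n}$, where $n$ is the least $|i|$ such that $x_i\ne x_i'$. The \emph{cylinder} $C_r(x)$ of radius $r$ consists of the points that agree with $x$ on $[-r,r]$. A \emph{word} is a finite subword of a point of $X$.

There are no periodic points in $X$, so no point is eventually periodic in either direction. We will use the following standard facts.
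\begin{itemize}
\item[(S1)] For every $N$ there is $\rho(N)$ such that $C\cap\varphi^iC=\emptyset$ for every cylinder $C$ of radius at least $\rho(N)$ and all $0<|i|\le N$. In particular, distinct occurrences of a long word start far apart.
\item[(S2)] Every word occurs in all points of $X$ with uniformly bounded gaps.
\item[(S3)] Every word has at least two infinite extensions to the right, and at least two to the left.
\end{itemize}
For (S3), note that two occurrences of a word with a unique extension would make a point eventually periodic.

\subsection{Full groups}
The \emph{topological full group} $\F(X)$ consists of the homeomorphisms $g$ of $X$ such that $gx=\varphi^{k(g,x)}x$ for a continuous function $k(g,\cdot):X\arr\Z$, called the \emph{cocycle} of $g$. We have $k(gh,x)=k(g,hx)+k(h,x)$.

For a non-empty clopen set $U$, let $\F(U)$ be the subgroup of elements fixing the complement $U^c$ pointwise, and let $\A(U)$ be its derived subgroup. The group $\F(U)$ is the topological full group of the first return map to $U$, which is again conjugate to an infinite minimal subshift. Hence $\A(U)$ is simple and finitely generated~\cite{matui1}.

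If $V,\varphi^iV,\varphi^jV$ are disjoint clopen subsets of $U$, then the \emph{3-cycle} permuting them by powers of $\varphi$ is a commutator of two transpositions, so it belongs to $\A(U)$. The commutator of the first return map to $V$ with a transposition moving $V$ has infinite order. Taking such elements with disjoint supports, we see that $\A(U)$ contains $\Z^n$ for every $n$.

\begin{lemma}
\label{lem:moves}
Let $x_1,\ldots,x_m\in U$ and $n_1,\ldots,n_m\in\Z$ be such that $x_i\mapsto\varphi^{n_i}x_i$ is a well defined injective map to $U$. Then some $g\in\A(U)$ coincides with $\varphi^{n_i}$ on a neighborhood of $x_i$ for every $i$. If the $n_i$ are fixed and $(x_1,\ldots,x_m)$ ranges over a compact set of such tuples, then $g$ can be taken from a finite set, and the neighborhoods can be taken to be cylinders of a fixed radius.
\end{lemma}

\begin{proof}
Extend the map to a permutation of a finite subset $E\subset U$ that preserves each $\varphi$-orbit and is even on it. Write it as a product of cycles of length 3, each inside one orbit. Replace each cycle by a 3-cycle of small clopen sets containing no other points of $E$. The product has cocycle $n_i$ at $x_i$, hence near $x_i$. The last statement follows by compactness.
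\end{proof}

\subsection{Oscillation of points}
Fix finite generating sets of $\A(X)$ and $\A(Y)$. We use the right-invariant word metric $d(g,h)=|gh^{-1}|$. An \emph{$M$-path} is a sequence $(g_j)$ whose \emph{steps} $g_{j+1}g_j^{-1}$ have length at most $M$. A set is \emph{$M$-connected} if any two of its elements are joined by an $M$-path inside it. It is \emph{coarsely connected} if it is $M$-connected for some $M$.

\begin{defi}
For $x\in X$ and a non-empty set $P\subset\A(X)$, put
\[\osc(x,P)=\sup_{g,h\in P}|k(g,x)-k(h,x)|,\qquad \Mov(P)=\{x\in X\;:\;\osc(x,P)=\infty\}.\]
\end{defi}

We have $\osc(x,Ph)=\osc(hx,P)$. Replacing $P$ by a set at bounded Hausdorff distance changes $\osc(x,P)$ by a bounded amount, and does not change $\Mov(P)$. By Lemma~\ref{lem:moves}, $\Mov(\A(U))=U$.

\begin{lemma}
\label{lem:osc}
For all $M,R$ there exist $r,D$ such that the following holds for every $M$-connected set $P\subset\A(X)$ containing $1$.
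\begin{enumerate}
\item If $\osc(x,P)\le R$, then $k(g,\cdot)$ is constant on $C_r(x)$ for every $g\in P$.
\item If $\osc(x,P)\le R$ for all $x\in X$, then the diameter of $P$ is at most $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $r_0$ so that the cocycles of all elements of length at most $M$ are constant on cylinders of radius $r_0$, and put $r=r_0+R$. Then (1) follows by induction along an $M$-path from $1$ to $g$. In (2), the cocycles of the elements of $P$ are bounded by $R$ and are constant on cylinders of radius $r$. There are only finitely many such functions.
\end{proof}

\begin{lemma}
\label{lem:mov}
Let $P\subset\A(X)$ be coarsely connected. Then $\Mov(P)$ is closed, and it is non-empty if $P$ is unbounded. If $\Mov(P)$ is contained in a non-empty clopen set $V$, then $P$ lies in a bounded neighborhood of a finitely generated subgroup of $\A(X)\cap\F(V)$.
\end{lemma}

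\begin{proof}
We may add $1$ to $P$. The first two statements follow from Lemma~\ref{lem:osc} and compactness of $X$. Similarly, if $\Mov(P)\subset V$, then the elements of $P$ have finitely many restrictions to $V^c$. For $g\in P$ choose $t(g)$ with the same restriction from a fixed finite subset of $P$, so that $t(1)=1$. The elements $t(g)^{-1}g$ form a subset of $\A(X)\cap\F(V)$ at finite Hausdorff distance from $P$. This subset is coarsely connected and contains $1$, so it lies in a finitely generated subgroup of $\A(X)\cap\F(V)$.
\end{proof}

\subsection{Quasi-isometries}
A map $f:\A(Y)\arr\A(X)$ is an \emph{$L$-quasi-isometry} if there is a map $\bar f:\A(X)\arr\A(Y)$ such that $f$ and $\bar f$ are $L$-Lipschitz and both of their compositions are within distance $L$ of the identity. Every quasi-isometry is an $L$-quasi-isometry for some $L$.

Let $\Omega_L$ be the set of $L$-quasi-isometries with $f(1)=1$. It is compact in the topology of pointwise convergence. For an $L$-quasi-isometry $f$ and $h\in\A(Y)$, put
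\[f_h(g)=f(gh)f(h)^{-1}.\]
Then $f_h\in\Omega_L$ and $(f_h)_g=f_{gh}$.

All constants may depend on the two subshifts and the generating sets. In the proofs, a quantity is \emph{bounded} if it has a bound depending only on the data on which the constants in the statement may depend.

\section{Recovering the Cantor set}

\begin{proposition}
\label{pr:stuck}
For all $L,M,R$ there exists $R'$ with the following property. Let $f:\A(Y)\arr\A(X)$ be an $L$-quasi-isometry and let $P\subset\A(Y)$ be $M$-connected. If $\osc(y,P)\le R$ for some $y\in Y$, then $\osc(x,f(P))\le R'$ for some $x\in X$.
\end{proposition}

\begin{proof}
After composing $f$ with a right translation, we may assume that $1\in P$. By Lemmas~\ref{lem:osc} and~\ref{lem:moves}, there is a cylinder $U\ni y$ of bounded radius on which every $h\in P$ coincides with an element $t(h)$ of bounded length, with $t(1)=1$. Replacing each $h$ by $t(h)^{-1}h$ and increasing $M$, we may assume that $P$ fixes $U$ pointwise. Then $P$ commutes with $\A(U)$.

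There are finitely many possibilities for $U$. Fix a Cayley graph of $\A(U)$ for each of them. There is a bounded $L_1$ such that
\begin{equation}
\label{eq:product}
d(f(ah),f(a'h'))\le L_1
\end{equation}
whenever $a,a'\in\A(U)$ are equal or adjacent and $h,h'\in P$ satisfy $d(h,h')\le M$.

\smallskip
\emph{Step 1: labels of paths.}
Choose $m$ such that the cocycle of every element of $\A(X)$ of length at most $4L_1$ is bounded by $m$ and is constant on cylinders of radius $m$. Fix $x_0\in X$, and let $B$ be the cylinder around $x_0$ of radius $\max(5m,\rho(8m))$. The sets $\varphi^iB$ for $|i|\le 4m$ are pairwise disjoint, and each lies in a cylinder of radius $m$.

A \emph{cell} is a map $B\arr X$ of the form $\iota(g,i)=g^{-1}\varphi^i|_B$, where $g\in\A(X)$ and $i\in\Z$. Let $\Lambda$ be the right-angled Artin group generated by the cells, in which two cells commute if their images are disjoint. We give $\Lambda$ the word metric of this countable generating set.

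If $|s|\le 4L_1$ and $|i|\le 4m$, then $k(s,\cdot)$ takes a single value on $\varphi^iB$. Let $s*i$ be $i$ plus this value. Then $\iota(sg,s*i)=\iota(g,i)$. Let $\chi$ be the indicator function of the positive integers. For $|s|\le L_1$ define
\[\ell(g,sg)=\prod_{|i|\le m}\iota(g,i)^{\chi(s*i)-\chi(i)}\in\Lambda.\]
The factors commute. The inequality $\chi(s*i)\ne\chi(i)$ is possible only when both $|i|$ and $|s*i|$ are at most $m$, so $\ell(sg,g)=\ell(g,sg)^{-1}$. The \emph{label} of an $L_1$-path is the product of the labels $\ell(g_j,g_{j+1})$ in order.

A closed $L_1$-path $g_0,\ldots,g_4=g_0$ has trivial label. Indeed, every cell in its label is of the form $\iota(g_0,i)$ with $|i|\le 2m$. These cells commute, and the total exponent of each is a telescoping sum of differences of values of $\chi$, equal to zero.

Labels control displacements. On the orbit of $x\in X$, place a cut between $b$ and $\varphi b$ for every point $b\in B$ of the orbit. By (S2), the gaps between the cuts are at most some bounded $N$. Consider the homomorphism $\Lambda\arr\Z$ sending a cell to $1$ if its image contains $x$, and to $0$ otherwise. It maps $\ell(g,sg)$ to the signed number of cuts between $gx$ and $sgx$. Hence, if a path from $g$ to $g'$ has label $\ell$, then
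\begin{equation}
\label{eq:displacement}
|k(g',x)-k(g,x)|\le N(|\ell|+1)\qquad\text{for all $x\in X$.}
\end{equation}

\smallskip
\emph{Step 2: there is a closed path $\gamma$ of bounded length in the Cayley graph of $\A(U)$, based at $1$, such that $f(\gamma)$ has non-trivial label.}
Let $\mu$ be a $\varphi$-invariant probability measure. The image of every cell has measure $\mu(B)>0$, so a set of pairwise commuting cells has at most $D=\lfloor 1/\mu(B)\rfloor$ elements. The Cayley graph of $\Lambda$ is therefore the 1-skeleton of a CAT(0) cube complex of dimension at most $D$. By a theorem of N.~Wright~\cite{wright}, which does not require local finiteness, it has asymptotic dimension at most $D$. Thus, for every $K$, we can color $\Lambda$ with $D+1$ colors so that the monochromatic $K$-connected sets have uniformly bounded diameters.

Fix an embedding $\Z^{D+1}\le\A(U)$. Call two points of $\Z^{D+1}$ neighbors if they are at $\ell^\infty$-distance one, and let $\lambda$ bound the distance in $\A(U)$ between neighbors. Fix a coloring of $\Lambda$ for $K=\lambda(2m+1)$.

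Suppose that $f(\gamma)$ has trivial label for all closed paths $\gamma$ at $1$ of length at most $2\lambda(n+1)+1$. Then the labels define a map $\Psi$ from the ball of radius $\lambda(n+1)$ in $\A(U)$ to $\Lambda$, such that $\Psi(a')=\Psi(a)\ell(f(a),f(a'))$ for adjacent $a,a'$. Pull the coloring back to the cube $\{0,\ldots,n\}^{D+1}$. By the Hex theorem~\cite{gale}, there is a monochromatic chain $Q$ of neighbors joining two opposite faces. The set $\Psi(Q)$ is $K$-connected, so it has bounded diameter. By~\eqref{eq:displacement}, all points of $X$ have bounded oscillation on $f(Q)$. By Lemma~\ref{lem:osc}(2), applied to a translate, $f(Q)$ has bounded diameter. Hence $Q$ has bounded cardinality, and $n$ is bounded. This proves Step 2.

\smallskip
\emph{Step 3: sliding the loop along $P$.}
For $h\in P$, let $\ell_h$ be the label of $f(\gamma h)$. If $d(h,h')\le M$, then by~\eqref{eq:product} the loops $f(\gamma h)$ and $f(\gamma h')$ are joined by a ring of closed $L_1$-paths with four steps. It follows that all $\ell_h$ are conjugate to $\ell_1\ne 1$.

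Let $T$ be a minimal finite set of cells such that $\ell_1$ is conjugate into $\langle T\rangle$. It is non-empty. Suppose that $\ell_1$ is also conjugate into $\langle T'\rangle$. Applying the retraction $\Lambda\arr\langle T'\rangle$ that kills all other cells, we see that $\ell_1$ is conjugate into $\langle T\cap T'\rangle$. Hence $T\subset T'$.

Fix $\iota\in T$ and put $x=\iota(x_0)$. We have shown that $\iota$ appears in the product defining $\ell_h$ for every $h\in P$. So $\iota=\iota(f(ah),i)$ for some vertex $a$ of $\gamma$ and some $|i|\le m$, which gives $f(ah)x=\varphi^ix_0$. The distance from $f(ah)$ to $f(h)$ is bounded. Therefore $f(h)x=\varphi^jx_0$ with $|j|$ bounded, for every $h\in P$.
\end{proof}

\begin{proposition}
\label{pr:disjoint}
Let $Y=U_1\sqcup U_2$ be a partition into non-empty clopen sets, and let $H_1,H_2$ be finitely generated groups with $\A(U_i)\le H_i\le\A(Y)\cap\F(U_i)$. For every $L$ there exists $R$ such that
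\[\min\{\osc(x,f(H_1)),\ \osc(x,f(H_2))\}\le R\]
for every $L$-quasi-isometry $f:\A(Y)\arr\A(X)$ and every $x\in X$.
\end{proposition}

\begin{proof}
Fix Cayley graphs of $H_1$ and $H_2$, and identify $H_1H_2$ with their product. Put $\Phi(a,b)=k(f(ab),x)-k(f(1),x)$. Along an edge of the product graph, $\Phi$ changes by at most a bounded number $\lambda$. Suppose that $Q$ is a connected set of vertices on which $\Phi$ varies by at most $4\lambda$. Applying Proposition~\ref{pr:stuck} to $\bar f$ and $f(Q)$, we get
\begin{equation}
\label{eq:level}
\osc(y,Q)\le R_1\quad\text{for some $y\in Y$,}
\end{equation}
where $R_1$ is bounded.

By compactness of $U_i$, there is a closed path $c_i$ at $1$ in $H_i$ such that $\osc(y,c_i)>R_1$ for all $y\in U_i$. Its right translates by elements of $H_i$ have the same property. Let $T$ be an integer larger than twice the length of each $c_i$ plus two. We claim that $R=8\lambda T$ works.

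Otherwise there are edge paths $(a_s)_{0\le s\le N_1}$ in $H_1$ and $(b_t)_{0\le t\le N_2}$ in $H_2$, starting at $1$, such that $|\Phi(a_{N_1},1)|$ and $|\Phi(1,b_{N_2})|$ are larger than $4\lambda T$. In particular, $N_i>4T$. Inserting a translate of $c_i$ at every vertex, we may assume that any $T$ consecutive edges of either path contain such a translate.

Extend $\Phi(a_s,b_t)$ to a continuous function on $[0,N_1]\times[0,N_2]$, by cutting each unit square into two triangles and interpolating linearly. Let us show that some level set has a connected subset $K$ both of whose projections are longer than $T$.

The level set of the value $\Phi(a_{N_1},1)/2$ separates the two bottom corners. Since the rectangle is unicoherent, one of its components $K_1$ separates them. So $K_1$ meets the bottom side and one of the other three sides. It avoids the $T\times T$ squares at both bottom corners, since on such a square the function differs from its value at the corner by at most $2\lambda T$. If $K_1$ meets the left or the right side, we take $K=K_1$. Otherwise $K_1$ joins the bottom to the top. In the same way, using the two left corners, we either find $K$ or get a connected subset $K_2$ of a level set joining the left side to the right side. In the remaining case $K_1$ and $K_2$ intersect, and we take $K=K_1\cup K_2$.

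Let $Q$ be the set of pairs $(a_s,b_t)$ such that $(s,t)$ is a vertex of a unit square meeting $K$. It is connected, and $\Phi$ varies on it by at most $4\lambda$. Its projection to $H_i$ contains a translate of $c_i$ for $i=1,2$. The cocycle of an element of $H_1H_2$ on $U_i$ depends only on its projection to $H_i$. Hence $\osc(y,Q)>R_1$ for all $y\in Y$, which contradicts~\eqref{eq:level}.
\end{proof}

\begin{proposition}
\label{pr:homeo}
For every quasi-isometry $f:\A(Y)\arr\A(X)$ there is a unique homeomorphism $\xi_f:Y\arr X$ such that
\[\Mov(f(P))=\xi_f(\Mov(P))\]
for all coarsely connected sets $P\subset\A(Y)$.
\end{proposition}

\begin{proof}
Let $U$ be a non-empty proper clopen subset of $Y$. The sets $\Mov(f(\A(U)))$ and $\Mov(f(\A(U^c)))$ are closed and non-empty by Lemma~\ref{lem:mov}, and disjoint by Proposition~\ref{pr:disjoint}. So there is a non-empty proper clopen set $V\subset X$ with
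\begin{equation}
\label{eq:matched}
\Mov(f(\A(U)))\subset V,\qquad \Mov(f(\A(U^c)))\subset V^c.
\end{equation}

Let $Q_1,Q_2\subset\A(X)$ be coarsely connected, with $\Mov(Q_1)\subset V$ and $\Mov(Q_2)\subset V^c$. By Lemma~\ref{lem:mov}, the set $Q_1\cup f(\A(U))$ lies in a bounded neighborhood of a finitely generated group $G_1$ with $\A(V)\le G_1\le\A(X)\cap\F(V)$. Choose $G_2$ in the same way for $Q_2\cup f(\A(U^c))$ and $V^c$. The sets $\Mov(\bar f(G_1))$ and $\Mov(\bar f(G_2))$ contain $U$ and $U^c$, respectively, and they are disjoint by Proposition~\ref{pr:disjoint}. So they are equal to $U$ and $U^c$. Hence
\[\Mov(\bar f(Q_1))\subset U,\qquad\Mov(\bar f(Q_2))\subset U^c.\]

Taking $Q_1=\A(V)$ and $Q_2=\A(V^c)$, we obtain~\eqref{eq:matched} with $f,U,V$ replaced by $\bar f,V,U$. So the same argument applies in the other direction. Consequently, for every coarsely connected $P$,
\[\Mov(P)\subset U\quad\Longleftrightarrow\quad\Mov(f(P))\subset V.\]
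By symmetry, every non-empty proper clopen set $V$ corresponds in this way to some $U$. Testing on $P=\A(U)$ and $P=\bar f(\A(V))$ shows that the correspondence preserves inclusion in both directions. It is therefore an isomorphism of the Boolean algebras of clopen sets. By Stone duality, it is induced by a homeomorphism $\xi_f$. The formula follows, since a closed set is the intersection of the clopen sets containing it. Uniqueness follows from $\Mov(\A(U))=U$.
\end{proof}

By uniqueness, quasi-isometries at bounded distance from each other induce the same homeomorphism, and $\xi_{f\circ f'}=\xi_f\xi_{f'}$. The right translation by $h$ induces $h^{-1}$, so
\begin{equation}
\label{eq:translate}
\xi_{f_h}=f(h)\,\xi_f\,h^{-1}.
\end{equation}

\begin{proposition}
\label{pr:uniform}
Fix $L$.
\begin{enumerate}
\item For every non-empty proper clopen set $U\subset Y$ there is $R$ such that $|k(f(a),\xi_fy)|\le R$ for all $f\in\Omega_L$, $y\in U$, and $a\in\A(U^c)$.
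\item The families $\{\xi_f\}$ and $\{\xi_f^{-1}\}$, for $f\in\Omega_L$, are equicontinuous.
\end{enumerate}
\end{proposition}

\begin{proof}
The points of $\xi_f(U)$ have infinite oscillation on $f(\A(U))$, and the other points have infinite oscillation on $f(\A(U^c))$. So Proposition~\ref{pr:disjoint} gives $R$, independent of $f$, such that
\[\xi_f(U)=\{x\in X\;:\;\osc(x,f(\A(U^c)))\le R\}.\]
This proves (1). By Lemma~\ref{lem:osc}(1), this set is a union of cylinders whose radius does not depend on $f$. Hence the maps $\xi_f^{-1}$ are equicontinuous. Now apply this to the $L$-quasi-isometries $g\mapsto\bar f(g)\bar f(1)^{-1}$, which induce $\bar f(1)\xi_f^{-1}$. Since $|\bar f(1)|\le L$, the maps $\xi_f$ are equicontinuous too.
\end{proof}

\section{Recovering the orbits}
\label{s:shift}

Fix $L$ and write $\Omega=\Omega_L$. The bound in Proposition~\ref{pr:uniform}(1) may grow as the support of $a$ approaches $y$. The aim of this section is to remove this dependence for a family of 3-cycles. We begin with the limiting case, in which the support shrinks to three points.

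\begin{defi}
For $\varepsilon>0$, let $\Rel_\varepsilon$ be the set of pairs $(q,q')\in X\times X$ for which there are points $y,y_1,y_2\in Y$ and sequences $f^n\in\Omega$, $\tau_n\in\A(Y)$ such that
\begin{enumerate}
\item $\dist(y,y_i)\ge\varepsilon$ for $i=1,2$;
\item for every clopen set $U\supset\{y,y_1,y_2\}$, we have $\tau_n\in\A(U)$ for all large $n$;
\item $q=\lim\xi_{f^n}(y)$ and $q'=\lim\xi_{(f^n)_{\tau_n}}(y)$.
\end{enumerate}
\end{defi}

The relation $\Rel_\varepsilon$ is symmetric, since $((f^n)_{\tau_n})_{\tau_n^{-1}}=f^n$.

\begin{lemma}
\label{lem:travel}
For every $\varepsilon>0$ there exist $\varepsilon'>0$ and positive integers $M,r,R$ with the following property. For every $(q,q')\in\Rel_\varepsilon$ there are integers $(p_j)_{j\in\Z}$ with $p_0=0$ and $|p_{j+1}-p_j|\le M$ such that:
\begin{enumerate}
\item[(a)] For every $j$ there is $|m|\le M$ with $(\varphi^{j+m}q,\varphi^{p_j}q')\in\Rel_{\varepsilon'}$.
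\item[(b)] Let $a\le b$, and suppose that some $x\in X$ agrees with $q$ on $[a-r,b+r]$ and differs from $q$ at both $a-r-1$ and $b+r+1$. Then there is $e\in\Z$ such that $|p_a-a-e|\le R$, $|p_b-b-e|\le R$, and
\[q'_{i+e}=q_i\qquad\text{for $a+R\le i\le b-R$.}\]
\end{enumerate}
\end{lemma}

\begin{proof}
Passing to a subsequence, we may assume that $f^n\to\omega$ and $(f^n)_{\tau_n}\to\omega'$ in $\Omega$. By Proposition~\ref{pr:uniform}(2), we may also assume that the induced homeomorphisms converge uniformly to homeomorphisms $\eta$ and $\eta'$. For $g\in\A(Y)$ put
\[\eta_g=\omega(g)\eta g^{-1},\qquad\eta'_g=\omega'(g)\eta'g^{-1}.\]
By~\eqref{eq:translate}, these are the limits of the homeomorphisms induced by $(f^n)_g$ and $(f^n)_{g\tau_n}$. So they and their inverses are equicontinuous, with a modulus depending only on $L$. We have $(f^n)_{g\tau_n}=((f^n)_g)_{g\tau_ng^{-1}}$. Hence Proposition~\ref{pr:uniform}(1), applied to a cylinder around a point $z\in Y$, gives the following.
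\begin{itemize}
\item[($*$)] If $z$ is at distance at least $\kappa>0$ from $gy,gy_1,gy_2$, then $\eta_g'z=\varphi^\delta\eta_gz$ with $|\delta|$ bounded in terms of $\kappa$.
\end{itemize}

We now move $q=\eta y$ along its orbit, keeping the points $\eta y_1,\eta y_2$ away from it. By equicontinuity, $\dist(q,\eta y_i)\ge\varepsilon_1$ for some $\varepsilon_1>0$ depending only on $\varepsilon$. Using (S1), decrease $\varepsilon_1$ so that for all $x,x'\in X$ at most one of $x',\varphi x',\varphi^2x'$ is within $\varepsilon_1$ of $x$. Let $(x,x',x'')$ be a triple with $x'$ and $x''$ at distance at least $\varepsilon_1$ from $x$. For each sign there is $m\in\{0,1,2\}$ such that $(\varphi^{\pm1}x,\varphi^mx',\varphi^mx'')$ is again such a triple. For a fixed sign and $m$, the triples with this property form a compact set. So Lemma~\ref{lem:moves} gives a path $(v_j)_{j\in\Z}$ in $\A(X)$ with bounded steps such that
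\[v_0=1,\qquad v_jq=\varphi^jq,\qquad\dist(v_jq,v_j\eta y_i)\ge\varepsilon_1.\]

Choose $g_j\in\A(Y)$ with $g_0=1$ and $d(\omega(g_j),v_j)\le L$. Put $v_j'=\omega'(g_j)$ and $p_j=k(v_j',q')$. The path $(v'_j)$ also has bounded steps. Let $M$ be such that the steps of both paths, and all elements of length at most $L$, have cocycles bounded by $M$ and constant on cylinders of radius $M$.

The maps $\zeta_j=v_j\eta g_j^{-1}$ differ from $\eta_{g_j}$ by elements of length at most $L$, so they and their inverses are equicontinuous. Hence $\dist(g_jy,g_jy_i)\ge\varepsilon'$ for some $\varepsilon'$ depending only on $\varepsilon$. The points $g_jy,g_jy_1,g_jy_2$ and the sequences $(f^n)_{g_j}$, $g_j\tau_ng_j^{-1}$ show that $(\omega(g_j)q,v_j'q')\in\Rel_{\varepsilon'}$. This proves (a).

The maps $\eta'_{g_j}\zeta_j^{-1}=v_j'\eta'\eta^{-1}v_j^{-1}$ are equicontinuous, and they send $\varphi^jq$ to $\varphi^{p_j}q'$. Choose $r\ge M$ with $2^{-r}<\varepsilon_1$ so that they map every cylinder of radius $r$ into a cylinder of radius $M$. Let $x$ be as in (b), and put $z=v_a^{-1}\varphi^ax$ and $z'=\eta'\eta^{-1}z$. For $a\le j\le b$ we have $\varphi^jx\in C_r(\varphi^jq)$. By induction on $j$, it follows that
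\[v_jz=\varphi^jx,\qquad v_j'z'\in C_M(\varphi^{p_j}q'),\qquad v_j'z'=\varphi^{p_j-p_a}v_a'z'.\]

For $j\in\{a,b\}$, the point $v_jz$ is at distance exactly $2^{-r-1}$ from $v_jq$, hence at distance at least $\varepsilon_1$ from each $v_j\eta y_i$. We can therefore apply ($*$) to $g_j$ and $\zeta_j^{-1}v_jz$, with $\kappa$ depending only on $\varepsilon$. It shows that $v_j'z'=\varphi^{\delta}v_jz$ with $|\delta|\le R$, where $R$ is bounded.

Consequently, there is $e$ such that $v_j'z'=\varphi^{p_j-e}x$ for all $a\le j\le b$, and $|p_j-e-j|\le R$ for $j\in\{a,b\}$. The inclusion $\varphi^{p_j-e}x\in C_M(\varphi^{p_j}q')$ means that $x_i=q'_{i+e}$ whenever $|i-(p_j-e)|\le M$. These intervals cover $[a+R,b-R]$, where $x$ agrees with $q$.
\end{proof}

\begin{proposition}
\label{pr:limit}
For every $\varepsilon>0$ there exists $C$ such that every pair $(q,q')\in\Rel_\varepsilon$ satisfies $q'=\varphi^iq$ for some $|i|\le C$.
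\end{proposition}

\begin{proof}
Let $\varepsilon',M,r,R$ and $(p_j)$ be as in Lemma~\ref{lem:travel}. Say that a word is \emph{$K$-rigid on the left} if all its occurrences in $X$ are preceded by the same $K$ letters, and define rigidity on the right similarly.

\smallskip
\emph{Case 1: for some $K$, no word is $K$-rigid on the left.}
Fix $j$ and a large $N$. There is a point $x$ that agrees with $q$ on $[j,N]$ but not on $[j-K,j-1]$. By (S3), we may choose it to differ from $q$ somewhere to the right of $N$. Lemma~\ref{lem:travel}(b) applies to $x$ with $j-K<a-r\le j$ and $b+r\ge N$. It gives $e$ such that
\[|p_j-j-e|\le C:=R+(M+1)(K+r)\]
and $q'_{i+e}=q_i$ for $j+r+R\le i\le N-r-R$. Letting $N\to\infty$, we obtain $e_j$ with $|p_j-j-e_j|\le C$ and $q'_{i+e_j}=q_i$ for all $i\ge j+r+R$. Since $q'$ is not eventually periodic, all $e_j$ are equal to $e_0$, and $|e_0|\le C$. Letting $j\to-\infty$ gives $q'=\varphi^{-e_0}q$.

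The same argument works if, for some $K$, no word is $K$-rigid on the right.

\smallskip
\emph{Case 2: for every $K$ there is a word that is $K$-rigid on the left and a word that is $K$-rigid on the right.}
Let $M',r',R'$ be the constants of Lemma~\ref{lem:travel} for $\varepsilon'$, and put $K=r'+R'$. By (S2), there are arbitrarily long words $u$ that are $K$-rigid on both sides. Take one of them; its length will be specified below. Extend $u$ by the $K$ forced letters on the right, and by all the forced letters on the left. There are finitely many of the latter, by (S3). The resulting word $w$ can be preceded by two different letters, and every occurrence of $u$ extends to an occurrence of $w$.

We claim that there is $K_1$, independent of $u$, with the following property. If $(s,s')\in\Rel_{\varepsilon'}$ and an occurrence of $w$ in $s$ starts at a position $i$ with $|i|\le M$, then an occurrence of $w$ in $s'$ starts in $[-K_1,K_1]$. Indeed, choose $x$ in which $w$ starts at $i$, such that $x_{i-1}\ne s_{i-1}$ and $x$ differs from $s$ somewhere to the right. Apply Lemma~\ref{lem:travel}(b) to $(s,s')$ and $x$, so that $a=i+r'$. The interval $[a+R',b-R']$ contains the occurrence of $u$. Hence $w$ starts in $s'$ at $i+e$, where $|e|\le R'+(M'+1)(M+r')$. This proves the claim.

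Let $E$ and $E'$ be the sets of starting positions of $w$ in $q$ and $q'$, and put $K_2=K_1+M$. By Lemma~\ref{lem:travel}(a), the symmetry of $\Rel_{\varepsilon'}$, and the claim, if $p_j$ is within $M$ of $E'$, then $j$ is within $K_2$ of $E$. Choose $u$ so long that distinct occurrences of $w$ start more than $2M(K_2+1)$ apart. Then for all $j_1\le j_2$,
\begin{equation}
\label{eq:count}
|E'\cap[p_{j_1},p_{j_2}]|\le|E\cap[j_1-K_2,j_2+K_2]|.
\end{equation}
To see this, for each point on the left choose $j\in[j_1,j_2]$ with $p_j$ within $M$ of it, and then a point of $E$ within $K_2$ of $j$. Two points assigned to the same element of $E$ are at most $2MK_2+2M$ apart, so they coincide.

By (S3), Lemma~\ref{lem:travel}(b) applies to $(q,q')$ with $-a$ and $b$ arbitrarily large. Let $e$ be the integer it provides, and put $c=R+|w|$. The sets $E$ and $E'-e$ coincide on $[a+c,b-c]$. Suppose that $e<0$, and put $t=\min(-e,b-c)$. Since $p_a-e\le a+R$ and $p_0=0$, inequality~\eqref{eq:count} for $[a,0]$ gives
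\[|E\cap[a+c,t]|\le|E\cap[a-K_2,K_2]|.\]
So $E$ has at most $c+K_2$ points in $(K_2,t]$. By (S2), $t$ is bounded. As $b$ is large, $-e$ is bounded. If $e>0$, the same argument with $[0,b]$ bounds $e$.

Thus $q'_{i+e}=q_i$ on arbitrarily large intervals centered at $0$, with $|e|$ bounded independently of the interval. One value of $e$ works for all of them, and then $q'=\varphi^{-e}q$.
\end{proof}

Fix $r_0$ such that $U,\psi U,\psi^2U$ are disjoint for every cylinder $U\subset Y$ of radius $r_0$. For a clopen subset $V$ of such a cylinder, let $\theta_V$ be the 3-cycle equal to $\psi^2$ on $V$ and to $\psi^{-1}$ on $\psi V\cup\psi^2V$, with $\theta_\emptyset=1$. For $n\ge r_0$, call $(f,V,y)$ an \emph{$n$-triple} if $f\in\Omega$, $y\in Y$, and $V$ is a clopen subset of $Y$ contained in $C_n(y)\setminus\{y\}$. Put
\[\delta(f,V,y)=k(f(\theta_V),\xi_fy).\]
Since $\theta_V$ fixes $y$, formula~\eqref{eq:translate} gives $\xi_{f_{\theta_V}}y=\varphi^{\delta(f,V,y)}\xi_fy$.

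\begin{proposition}
\label{pr:cycles}
The function $\delta$ is bounded on the set of $r_0$-triples.
\end{proposition}

\begin{proof}
Call $e\in\Z$ an \emph{$l$-period} of $x\in X$ if $\varphi^ex\in C_l(x)$. By (S1), two $\rho(N)$-periods of a point that differ by at most $N$ are equal. We start with three observations.

\smallskip
(i) \emph{There is $C$ such that for every $l$ there is $n(l)\ge r_0$ with the following property: for every $n(l)$-triple $(f,V,y)$, the point $\xi_fy$ has an $l$-period within $C$ of $\delta(f,V,y)$.}

Take $C$ from Proposition~\ref{pr:limit} for $\varepsilon=2^{-r_0}$. If the property fails for some $l$, then there are $n$-triples $(f^n,V_n,y^n)$ violating it for all large $n$. Pass to a subsequence along which $y^n\to y$ and the images of $y^n$ under the homeomorphisms induced by $f^n$ and $(f^n)_{\theta_{V_n}}$ converge to points $q$ and $q'$. By equicontinuity, the images of $y$ have the same limits. So $(q,q')\in\Rel_\varepsilon$, with $y_i=\psi^iy$ and $\tau_n=\theta_{V_n}$. Hence $q'=\varphi^iq$ with $|i|\le C$. Then $\delta(f^n,V_n,y^n)-i$ is an $l$-period of $\xi_{f^n}y^n$ for large $n$, a contradiction.

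\smallskip
(ii) \emph{For every $n\ge r_0$ there is $R(n)$ with the following property: if $(f,V,y)$ is an $r_0$-triple, $V'\subset V$ is clopen, and $V\setminus V'$ is disjoint from $C_n(y)$, then $|\delta(f,V,y)-\delta(f,V',y)|\le R(n)$.}

Indeed, $\theta_V=\theta_{V\setminus V'}\theta_{V'}$, so the difference equals $\delta(f_{\theta_{V'}},V\setminus V',y)$. Since $\theta_{V\setminus V'}\in\A(C_n(y)^c)$, Proposition~\ref{pr:uniform}(1) bounds it.

\smallskip
(iii) \emph{Triples can be shifted.} By Lemma~\ref{lem:moves}, there is $r_1>r_0$ such that for every $y$ and each sign, some element $s$ of bounded length coincides with $\psi^{\pm1}$ on $\psi^iC_{r_1}(y)$ for $i=0,1,2$. We choose $s$ depending only on $y$ and the sign. The \emph{shift} of an $r_1$-triple $(f,V,y)$ is $(f_s,\psi^{\pm1}V,\psi^{\pm1}y)$. We have $\theta_{\psi^{\pm1}V}=s\theta_Vs^{-1}$. With $x=\xi_fy$, this gives
\[\xi_{f_s}(\psi^{\pm1}y)=f(s)x,\qquad\delta(f_s,\psi^{\pm1}V,\psi^{\pm1}y)=k(f(s\theta_V),x)-k(f(s),x).\]
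So there is a bounded $M$ such that a shift replaces $x$ by $\varphi^mx$ with $|m|\le M$, and changes $\delta$ by at most $2M$.

\smallskip
Put $l_1=\rho(2C+2M)+M$ and $n_1=\max(n(l_1),r_1)$. For an $n_1$-triple, let $e(f,V,y)$ be the unique $l_1$-period of $\xi_fy$ within $C$ of $\delta(f,V,y)$. If both a triple and its shift are $n_1$-triples, then they have the same value of $e$. Indeed, by (iii), both values are $(l_1-M)$-periods of $\xi_fy$, and they differ by at most $2C+2M$.

Put $l_2=\max(l_1,\rho(2C+R(n_1+1)))$ and $n_2=\max(n_1,n(l_2))$. Let $(f,V,y)$ be an $r_0$-triple. For an interval $I\supset[-n_2,n_2]$, let $V_I$ be the set of points of $V$ that agree with $y$ on $I$, and put $e_I=e(f,V_I,y)$. By (i) and uniqueness, $e_I$ is an $l_2$-period of $\xi_fy$.

We claim that $e_I$ does not depend on $I$. Let $I=[a,b]$ and $J=[a,b+1]$. Shift the triples $(f,V_I,y)$ and $(f,V_J,y)$ in the positive direction $j=b-n_1$ times. They remain $n_1$-triples throughout, so their values of $e$ do not change. The two resulting triples have the same quasi-isometry and the same point $\psi^jy$, and the set $\psi^j(V_I\setminus V_J)$ is disjoint from $C_{n_1+1}(\psi^jy)$. By (ii),
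\[|e_I-e_J|\le 2C+R(n_1+1).\]
Both numbers are $l_2$-periods of $\xi_fy$, so they are equal. Extending $I$ to the left is handled by negative shifts. This proves the claim.

Since $V$ is closed and $y\notin V$, the set $V_I$ is empty for large $I$. Hence $e_I=0$ for all $I$. It follows that $|\delta(f,V_{[-n_2,n_2]},y)|\le C$, and (ii) gives $|\delta(f,V,y)|\le C+R(n_2)$.
\end{proof}

\begin{proposition}
\label{pr:orbits}
There is $C$ such that for all $f\in\Omega$ and $y\in Y$ we have $\xi_f(\psi y)=\varphi^m\xi_f(y)$ for some $|m|\le C$.
\end{proposition}

\begin{proof}
Write $x\approx x'$ if $x'=\varphi^mx$ with $|m|$ bounded. Let $U=C_{r_0}(y)$ and $z\in U\setminus\{y\}$. Choose a cylinder $W\subset U$ containing $y$ but not $z$, and put $f'=f_{\theta_{U\setminus W}}$. Then $f'_{\theta_W}=f_{\theta_U}$. Apply Proposition~\ref{pr:cycles} to the triples $(f,U\setminus W,y)$ and $(f',W,z)$. Since $\theta_U$ has bounded length and $\theta_U^{-1}z=\psi z$, we get
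\[\xi_{f'}(y)\approx\xi_f(y),\qquad\xi_{f'}(z)\approx\xi_{f_{\theta_U}}(z)=f(\theta_U)\xi_f(\psi z)\approx\xi_f(\psi z).\]
Now let $z\to y$. The map $f'$ varies with $z$, but $\dist(\xi_{f'}(y),\xi_{f'}(z))\to 0$ by equicontinuity. Along a subsequence the exponents implicit in $\approx$ are constant. In the limit, $\xi_f(y)\approx\xi_f(\psi y)$.
\end{proof}

\section{Quasi-isometric rigidity}

\begin{proposition}
\label{pr:finite}
For every $L$ the set $\Xi_L=\{\xi_f\;:\;f\in\Omega_L\}$ is finite. Every $\xi\in\Xi_L$ satisfies $\xi\F(Y)\xi^{-1}=\F(X)$, and hence $\xi\A(Y)\xi^{-1}=\A(X)$.
\end{proposition}

\begin{proof}
Let $\xi=\xi_f$, and let $C$ be as in Proposition~\ref{pr:orbits}. The sets on which $\xi\psi\xi^{-1}$ equals $\varphi^m$, for $|m|\le C$, are closed, disjoint, and cover $X$. So they are clopen, and $\xi\psi\xi^{-1}\in\F(X)$. The same argument for the quasi-isometry $g\mapsto\bar f(g)\bar f(1)^{-1}$ gives $\xi^{-1}\varphi\xi\in\F(Y)$. Hence $\xi\F(Y)\xi^{-1}=\F(X)$. In particular, $\xi$ maps orbits onto orbits.

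Put $r=\rho(2C)+C$, and suppose that $\xi,\xi'\in\Xi_L$ satisfy $\xi'y\in C_r(\xi y)$ for all $y$. If $\xi\psi y=\varphi^m\xi y$ and $\xi'\psi y=\varphi^{m'}\xi'y$, then $\varphi^m\xi y$ and $\varphi^{m'}\xi y$ lie in one cylinder of radius $\rho(2C)$. So $m=m'$. It follows that for every $y$ there are integers $m_n$ with
\[\xi\psi^ny=\varphi^{m_n}\xi y,\qquad\xi'\psi^ny=\varphi^{m_n}\xi'y\qquad(n\in\Z).\]
Thus $\xi y$ and $\xi'y$ agree at every coordinate $m_n$. These integers exhaust $\Z$, so $\xi=\xi'$. The set $\Xi_L$ is therefore uniformly separated in the uniform metric. It is also equicontinuous, so it is finite.
\end{proof}

\begin{theorem}
\label{th:main}
Let $X$ and $Y$ be infinite minimal subshifts. Every quasi-isometry $f:\A(Y)\arr\A(X)$ lies within bounded distance of a unique isomorphism, namely $h\mapsto\xi_fh\xi_f^{-1}$. In particular, the quasi-isometry group of $\A(X)$ is its automorphism group.
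\end{theorem}

\begin{proof}
Let $f$ be an $L$-quasi-isometry. Since $\xi_f=f(1)^{-1}\xi_{f_1}$, conjugation by $\xi_f$ maps $\F(Y)$ onto $\F(X)$ and $\A(Y)$ onto $\A(X)$. By~\eqref{eq:translate},
\[f(h)\,(\xi_fh\xi_f^{-1})^{-1}=\xi_{f_h}\xi_f^{-1}.\]
The right-hand side belongs to the finite set $\Xi_L\xi_f^{-1}$, so the distance from $f(h)$ to $\xi_fh\xi_f^{-1}$ is bounded.

If an automorphism $\alpha$ lies within bounded distance of the identity, then $\alpha(g)g^{-1}$ takes finitely many values. So the subgroup fixed by $\alpha$ has finite index. Since the group is infinite and simple, $\alpha$ is trivial. This proves uniqueness.
\end{proof}

\begin{corollary}
\label{cor:flip}
The groups $\A(X)$ and $\A(Y)$ are quasi-isometric if and only if the subshifts $X$ and $Y$ are flip conjugate.
\end{corollary}

\begin{proof}
A quasi-isometry $f$ gives a homeomorphism $\xi_f\psi\xi_f^{-1}\in\F(X)$ with the same orbits as $\varphi$. By a theorem of M.~Boyle (see~\cite{boyletomiyama,gps}), such a homeomorphism is conjugate to $\varphi$ or to $\varphi^{-1}$. Conversely, flip conjugate subshifts have isomorphic full groups.
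\end{proof}

\begin{example}
Let $X_\alpha$ be the Sturmian subshift of irrational slope $\alpha\in(0,1)$. It is classical that $X_\alpha$ and $X_\beta$ are flip conjugate exactly when $\beta\in\{\alpha,1-\alpha\}$. So the groups $\A(X_\alpha)$ for $\alpha<1/2$ are pairwise non-quasi-isometric, although all these subshifts have the same word complexity.
\end{example}

The last theorem follows from Proposition~\ref{pr:finite} by the usual quasi-action argument, as in~\cite{schwartz}.

\begin{theorem}
\label{th:rigid}
Let $X$ be an infinite minimal subshift, and let $\Gamma$ be a finitely generated group quasi-isometric to $\A(X)$. Then $\Gamma$ has a finite normal subgroup $K$ such that $\Gamma/K$ has a normal subgroup of finite index isomorphic to $\A(X)$.
\end{theorem}

\begin{proof}
Write $G=\A(X)$. Give $\Gamma$ a right-invariant word metric, and let $u:\Gamma\arr G$ be a quasi-isometry with quasi-inverse $\bar u$. The maps
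\[f^\gamma(g)=u(\bar u(g)\gamma^{-1}),\qquad\gamma\in\Gamma,\]
are $L$-quasi-isometries of $G$ for a single $L$, and $f^\gamma\circ f^{\gamma'}$ lies within bounded distance of $f^{\gamma\gamma'}$. Hence $\pi(\gamma)=\xi_{f^\gamma}$ defines a homomorphism from $\Gamma$ to the normalizer of $G$ in the group of homeomorphisms of $X$.

Put $c(\gamma)=f^\gamma(1)$. The map $c:\Gamma\arr G$ is finite-to-one, and $G=B\,c(\Gamma)$ for a finite set $B$. By~\eqref{eq:translate}, $c(\gamma)\pi(\gamma)$ belongs to the finite set $\Xi_L$ for every $\gamma$. It follows that $K=\ker\pi$ is finite, and that
\[\pi(\Gamma)\subset G\,\Xi_L,\qquad G\subset B\,\Xi_L\,\pi(\Gamma).\]
So $G\cap\pi(\Gamma)$ has finite index both in $\pi(\Gamma)$ and in $G$. Since $G$ is infinite and simple, this intersection is $G$.
\end{proof}

\end{document}
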